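\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{ithm}{Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{alem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}\newcommand{\cS}{\mathcal S}\newcommand{\cF}{\mathcal F}
\newcommand{\m}{\mathfrak m}\newcommand{\q}{\mathfrak q}\newcommand{\sT}{\mathsf T}
\newcommand{\uom}{\underline{\omega}}\newcommand{\KM}{\mathrm{KM}}
\newcommand{\cl}{\mathrm{cl}}\newcommand{\Ig}{\mathrm{Ig}}\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\SL}{SL}
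\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GSO}{GSO}\DeclareMathOperator{\GO}{GO}\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Meas}{Meas}

\begin{document}
\title[Galois representations for completed homology]{Galois representations for completed homology over quadratic extensions of totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph{\textbf{Abstract}}
Let $F$ be a quadratic extension of a totally real field, and suppose that $F$ is neither totally real nor CM. We attach Galois representations, unconditionally, to $p$-adic families of automorphic forms on an inner form of $\PGL_2/F$. We treat every irreducible component of the big Hecke algebra through a supersingular classical point of weight zero, and the completed local ring of the eigenvariety at a regular non-critical classical point of weight zero. Classical points are not expected to be dense in these families, so interpolation is not available. We use instead a $p$-adic theta lift from completed homology to Hilbert--Siegel modular forms.

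\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In this paper we construct Galois representations over big Hecke algebras for a class of number fields which are neither totally real nor CM. We first recall why they are wanted. The patching method of Calegari and Geraghty \cite{CG}, and its extension to completed homology by Gee and Newton \cite{GN}, apply over any number field $F$, once one grants that the Hecke algebras involved carry Galois representations \cite[Conj.~3.3.3]{GN}. For $F$ totally real or CM this is a theorem of Scholze \cite{Sch}, up to a nilpotent ideal. His proof finds the locally symmetric space in the boundary of a Shimura variety, which cannot be done for other fields.

Suppose that $F$ is quadratic over a totally real field; an example is $\Q(\sqrt[4]{2})$. Following the method of \cite{HST,Tay,BH}, Boxer, Calegari, Gee and Pilloni \cite[Thm.~2.7.3]{BCGP} attached Galois representations to the \emph{classical} cusp forms of weight zero on $\PGL_2/F$. When the defect $l_0$ vanishes, one passes from classical forms to families by Zariski density. Here $l_0>0$, and density is expected to fail \cite{CM}. Our results show that a single classical point can suffice.

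We need some notation to state them. Let $F_0$ be totally real, and let $F/F_0$ be a quadratic extension with $r$ complex places, where $0<r<[F_0:\Q]$. The number of real places of $F$ is even. Let $D/F$ be the quaternion algebra ramified exactly at these places, and regard $G=D^\times/F^\times$ as a group over $F_0$. Its finite adelic points are $\PGL_2(\A_F^\infty)$. Its locally symmetric spaces $X_U$ are compact quotients of a product of $r$ hyperbolic $3$-spaces, and $q_0=l_0=r$.

Let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A_F)$ of weight zero, that is, cohomological for the trivial coefficient system. Write $\mathfrak n$ for its conductor and $a_w$ for its Hecke eigenvalues. Let $p\ge5$ be a prime which is unramified in $F$ and prime to $\mathfrak n$, and let $\cO$ be the ring of integers in a large enough finite extension $E/\Q_p$. Let $S$ consist of the places of $F_0$ which lie below a prime dividing $2p\mathfrak n$ or ramified in $F/\Q$, together with the places of $F$ above them. We use the tame level $U^p=U_0(\mathfrak n)^p$, and put $G_p=\prod_{w|p}\PGL_2(F_w)$ and $K_0=\prod_{w|p}\PGL_2(\cO_{F_w})$.

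Suppose first that $p$ splits completely in $F$ and that $\pi$ is \emph{supersingular}: no $a_w$ with $w|p$ is a unit. Then $\pi_p$ determines a block of representations of $G_p$. By Pa\v{s}k\=unas's theory \cite{Pas}, the summand of $\widetilde H_{q_0}(X_{U^p},\cO)$ in this block is $P\otimes_RN$. Here $P$ is a projective generator, $R=\End_{G_p}(P)$ is a power series ring over $\cO$ in $3[F:\Q]$ variables, and $N$ is a finite $R$-module. Let $\TT\subset\End_R(N)$ be the $R$-algebra generated by the $T_w$ with $w\notin S$. It contains the image of the big Hecke algebra defined as in \cite{GN}.

\begin{ithm}[Theorem \ref{thm:big}]\label{i:big}
In this situation $\pi$ defines a point $x$ of $\Spec\TT[1/p]$. Let $\TT(x)$ be the image of $\TT$ in its localisation at $x$.
\begin{enumerate}
\item Every irreducible component of $\Spec\TT(x)$ has dimension at least $1+2[F:\Q]-l_0$.
\item There is a continuous two-dimensional determinant of $G_{F,S}$, valued in $\TT(x)$, whose characteristic polynomial at $\Frob_w$ is $X^2-T_wX+q_w$ for every $w\notin S$.
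\end{enumerate}
\end{ithm}

The bound in (1) is the conjectured dimension of the big Hecke algebra. It exceeds $1+[F:\Q]$, the expected dimension of a family base changed from $F_0$. By (2), each point of each component through $x$ has a Galois representation, whether it is classical or not, and whether it has characteristic $0$ or $p$. No nilpotent ideal is needed. If the residual determinant is absolutely irreducible, we obtain a representation $G_{F,S}\to\GL_2(\TT(x))$.

Our second result has no splitting or supersingularity hypothesis. In particular it applies to Hida families.

\begin{ithm}[Theorem \ref{thm:eig}]\label{i:eig}
For each $w|p$ let $\alpha_w$ be a simple root of $X^2-a_wX+q_w$ with $v_p(\alpha_w)<1$. Let $\cO_x$ be the completed local ring, at $x=(\pi,(\alpha_w))$, of the eigenvariety attached to overconvergent homology in degree $q_0$. Then there is a continuous representation $G_{F,S}\to\GL_2(\cO_x)$ under which $\Frob_w$ has characteristic polynomial $X^2-T_wX+q_w$ for every $w\notin S$.
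\end{ithm}

These theorems fall short of \cite[Conj.~3.3.3]{GN} for such fields. We use an inner form at the real places, and we say nothing about components which contain no classical point. We do not prove local-global compatibility at $p$, or an $R=\TT$ theorem.

The proofs use the fact that $G$ is the projective similitude group of a four-dimensional quadratic space $V/F_0$. The Kudla--Millson lift \cite{KM} takes $H^r(X_U,\C)$ to Hilbert--Siegel modular forms of weight $2$. It is defined by an integral, so it makes no sense on a non-classical class. Kallal and Venkatesh \cite{KV,Kal} have announced an algebraic theory of indefinite theta functions, based on the equivariant coherent cohomology of non-ample line bundles on abelian varieties. We borrow this idea from them, but use none of their results. We apply it to $\cA\otimes\Lambda$, where $\Lambda\subset V$ is a lattice and $\cA$ is the universal abelian scheme on an Igusa tower, and we restrict the resulting class to the formal group of $\cA\otimes\Lambda$. This gives a theta class valued in $p$-adic measures, which we pair with completed cohomology. The pairing is modelled on Stevens's $\Lambda$-adic Shintani lift \cite{Ste}.

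The lift so obtained is defined only on classes invariant under an open subgroup of a torus in $G_p$. We show that such classes deform along the whole family. At the classical point the lift is non-zero by a theorem of Takeda, so no information is lost on any infinitesimal neighbourhood of that point. This produces the induction to $G_{F_0}$ of the representation we want, and we recover the representation itself by twisting, as in \cite{Tay,BH}.

Section \ref{sec:cl} recalls the classical lift and proves the non-vanishing statement that we need. Section \ref{sec:padic} constructs the $p$-adic lift. In Section \ref{sec:gal} we deduce a criterion for the existence of Galois representations, which we verify in Section \ref{sec:app}. Appendix \ref{app} contains a standard congruence argument.

\subsection{Notation}
We fix $\overline\Q_p\cong\C$, and enlarge $E$ freely. Its uniformiser is $\varpi$ and its residue field is $k$. We write $\A$ for the adeles of $F_0$, $\cO_p=\cO_{F_0}\otimes\Z_p$, $c$ for the non-trivial automorphism of $F/F_0$, and $\chi$ for the quadratic character of $F/F_0$. Finite places of $F_0$ are denoted $\q$, with residue field of order $q$. Frobenius elements are geometric, $\epsilon$ is the cyclotomic character, and determinants are as in \cite{Che}. Pontryagin duals are denoted $(-)^\vee$, and $C(-,-)$ denotes continuous functions.

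Since $p\ge5$ is unramified in $F$, the group $G(F_0)$ has no $p$-torsion, so it is harmless that $X_U$ may be an orbifold. A subscript $\pi$ means the generalised eigenspace for the eigenvalues $(a_w)_{w\notin S}$, after inverting $p$. By the Jacquet--Langlands correspondence, multiplicity one and Matsushima's formula,
\begin{equation}\label{eq:mats}
\dim H^i(X_{K_0U^p},E)_\pi=\binom r{i-r},\qquad \varinjlim_{U_p}H^r(X_{U_pU^p},E)_\pi\cong\pi_p.
\end{equation}
By \cite[Thm.~2.7.3]{BCGP} there is an irreducible representation $\rho_\pi:G_F\to\GL_2(\overline\Q_p)$ which, at almost all $w$, is unramified with Frobenius polynomial $X^2-a_wX+q_w$.

\section{Theta lifting I: The Kudla--Millson lift}\label{sec:cl}

\subsection{Orthogonal groups}\label{ss:orth}
Write $F=F_0(\sqrt\delta)$. Choose a totally definite quaternion algebra $D_0/F_0$ whose finite ramification is empty or consists of one inert place. Then $D\cong D_0\otimes F$. Let
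\[V=D_0^{\tr=0}\oplus F_0\sqrt\delta\subset D,\]
with the quadratic form $Q(x)=\frac12(x,x)$ given by the reduced norm. Its discriminant character is $\chi$. It has signature $(3,1)$ at the $r$ places $\sigma$ below complex places of $F$, and is positive definite at the others. Put $H=\GSO(V)$, with multiplier $\nu$. Then $H=(D^\times\times F_0^\times)/F^\times$ and $H/\mathbb G_m=G$; see \cite{HST,Rob}. The symmetric space $X_G$ is the product of the spaces of negative lines in the $V_\sigma$. The multipliers of $H(F_{0,\q})$ are the norms from $F_\q$, and those of $H(F_0)$ are the totally positive norms from $F$.

Call an odd place $\q$ \emph{good} if it is unramified in $F/\Q$ and in $D_0$, and $\delta$ is a unit there. A good place has a self-dual lattice $\Lambda_\q\subset V_\q$ respecting the displayed decomposition. We identify $G(\A^\infty)$ with $\PGL_2(\A_F^\infty)$ so that $\GSO(\Lambda_\q)$ maps onto $\PGL_2(\cO_{F,\q})$. We always choose $D_0$ and $\delta$ so that the places above $p$ are good. We can arrange in addition that any one given $\q\notin S$ is good.

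\subsection{The theta kernel}
For $x\in V^2$ let $Q(x)=\frac12((x_i,x_j))$. The group of pairs $(g,h)\in(\GSp_4\times H)(\A^\infty)$ with $\nu(g)=\nu(h)$ acts on the Schwartz space $\cS=\cS(V(\A^\infty)^2)$ by the Weil representation $\omega$ for the standard additive character $e$. In the usual notation for the Siegel parabolic,
\begin{equation}\label{eq:weil}
\begin{gathered}
\omega(m(a))f(x)=\chi(\det a)|\det a|^2f(xa),\qquad \omega(n(b))f(x)=e(\tr bQ(x))f(x),\\
\omega(\diag(1,1,\nu(h),\nu(h)),h)f(x)=|\nu(h)|^{-2}f(h^{-1}x).
\end{gathered}
\end{equation}
We say that $f$ is \emph{standard} at a good place $\q$ if its factor there is $1_{\Lambda_\q^2}$.

Let $\mathfrak H$ be the Hilbert--Siegel upper half space of genus $2$, and put
\[\widetilde Y=\Sp_4(F_0)\backslash(\mathfrak H\times\GSp_4(\A^\infty)).\]
This classifies abelian varieties $\cA$ of dimension $2[F_0:\Q]$ up to isogeny, with an action of $F_0$, a polarisation $\lambda$ and a level structure $\eta$. Its connected components $\widetilde Y_\nu$ are indexed by the multiplier $\nu\in(\A^\infty)^\times$ of $\eta$. The totally positive elements of $F_0^\times$ act by scaling $\lambda$, and the quotient is the Shimura variety $Y$.

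Let $\uom$ be the determinant of the Hodge bundle. We normalise the group actions on $\uom$ so that sections of $\uom^j$ over $Y$ are automorphic forms invariant under the connected centre at infinity, with the action by right translation. This differs from the tautological actions by powers of $|\nu|$ and of $N_{F_0/\Q}$.

For $\tau\in\mathfrak H$ define a closed $\SO(V_\R)$-invariant $2r$-form on $X_G\times V_\R^2$ by
\[\xi_\tau=\bigwedge_\sigma\tfrac1\pi\exp(-|t_\sigma|^2)\,dt_{\sigma,1}\wedge dt_{\sigma,2},\qquad t_\sigma=\sqrt{2\pi}\,(x_\sigma,z_\sigma)(\operatorname{Im}\tau_\sigma)^{1/2}\in\R^2.\]
Here $z_\sigma$ spans the negative line and $(z_\sigma,z_\sigma)=-1$; its sign does not matter. The Kudla--Millson form is $e(\tr\tau Q(x))\,\xi_\tau|_{X_G\times\{x\}}$ (see \cite{Bra} for this description). For $f\in\cS$ put
\[\KM_f(\tau,g,h)=\Big[\sum_{x\in V^2}(\omega(g,h)f)(x)\,e(\tr\tau Q(x))\,\xi_\tau|_{X_G\times\{x\}}\Big]\in\varinjlim_\Gamma H^{2r}(\Gamma\backslash X_G,\C),\]
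where $\Gamma$ runs over congruence subgroups of $\SO(V)(F_0)$.

We use the following results of \cite{KM}. This class is a holomorphic section of $\uom^2$ over $\widetilde Y_{\nu(h)}$. Its Fourier coefficients are supported on totally positive definite matrices, because the singular coefficients are multiples of the Euler form of a bundle of odd rank. Like any similitude theta kernel, it is also equivariant for rational pairs $(g,h)$ \cite{HST,Rob}. For $\varphi\in\varinjlim_UH^r(X_U,\C)$ the classical lift is
\[\Theta^{\cl}(\varphi,f)(\tau,g)=\int_{\SO(V)(F_0)\backslash(X_G\times\{h:\,\nu(h)=\nu(g)\})}\varphi\cup\KM_f(\tau,g,h).\]

\subsection{Non-vanishing}
\begin{defn}
A quadratic character $\psi$ of $G_F$ is \emph{admissible} if it is split at the places above $p$, and there is a place $u\notin S$, split over $F_0$, at which $\psi$ is ramified while $\psi^c$, $\rho_\pi$ and $\rho_\pi^c$ are not. We call $u$ a \emph{witness}. We let $\Sigma$ be the union of $S$, the places which are not good, and the places below those at which $\psi$ ramifies.
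\end{defn}

Multiplying by $\psi\circ\mathrm{Nrd}$ gives a $G_p$-equivariant map $\varphi\mapsto\psi\varphi$ on cohomology. It changes the tame level, and multiplies eigenvalues of $T_w$ by $\psi(w)$. By \eqref{eq:mats} we regard $v\in\pi_p$ as a cohomology class.

\begin{lem}\label{lem:takeda}
Let $\psi$ be admissible. There are $v\in\pi_p$ and $f=f^p\otimes f_p\in\cS$, standard outside $\Sigma$, with $\Theta^{\cl}(\psi v,f)\ne0$.
\end{lem}
\begin{proof}
Regard $\pi'=\pi\otimes\psi$ as a cuspidal representation of $H(\A)$ with trivial central character. Since $\pi'\not\cong\pi'^c$, every irreducible constituent $\Pi$ of its induction to $\GO(V)(\A)$ is cuspidal automorphic \cite{HST,Rob}. Takeda's theorem \cite{Tak} says that an infinite-dimensional cuspidal representation of $\GO(V)(\A)$ has a non-zero theta lift to $\GSp_4$ if all of its local components do. We choose these components using the conservation relation \cite{SZ}: the genera of first occurrence of a representation of an orthogonal group in four variables, and of its twist by $\det$, add up to $4$.

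At definite places we take the trivial representation, and outside $\Sigma$ the unramified constituent. These occur in genus $2$. At places of $\Sigma$ some constituent occurs in genus $2$, by conservation.

At an indefinite place, $\pi'_\sigma$ has $\SO(3)$-types of dimensions $3,5,7,\dots$. It has two extensions to $\OO(3,1)$, which differ by $\det$. Their three-dimensional $\OO(3)\times\OO(1)$-types are $\wedge^2\boxtimes1$ and $\mathrm{std}\boxtimes\mathrm{sgn}$. Each has degree $2$ in the sense of Howe, which is minimal. A type of minimal degree in a representation which occurs must be a joint harmonic \cite{How89}, and $\mathrm{std}\boxtimes\mathrm{sgn}$ is not one in genus $1$. So the second extension does not occur in genus at most $1$, and the first occurs in genus $2$. We take the first.

The lift of $\Pi$ is thus non-zero. The coefficients of the Kudla--Millson form span the joint harmonics of type $\wedge^2\boxtimes1$ \cite{KM}. By \cite[\S4]{How89} they generate, under $\mathfrak{sp}_4$, the part of that type in the maximal $\Pi_\sigma$-isotypic quotient of the Weil representation. So we may use this form at infinity, paired with the lowest type of $\Pi_\infty$, which gives the class in degree $r$.

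At $\q\notin\Sigma$ the spherical vector generates $\Pi_\q$, so by equivariance we may use it, and average $f_\q$ over $\OO(\Lambda_\q)$. The $\OO(\Lambda_\q)$-invariant Schwartz functions are generated by $1_{\Lambda_\q^2}$ under $\Sp_4(F_{0,\q})$ \cite[Ch.~5]{MVW}, so we may take $f_\q$ standard.

The theta integral over $\OO(V)$ is an average of integrals over $\SO(V)$ of vectors in $\pi'\oplus\pi'^c$, with test data of the same kind. The reflection in $\sqrt\delta$ exchanges the two summands, so $\Theta^{\cl}$ is non-zero on $\pi'$. Finally, the twisted new vector generates $\pi'$ at the places of $\Sigma$ away from $p$, so by equivariance we may use it there.
\end{proof}

Let $L\subset\GL_2(\cO_p)$ be the product of the scalars and a principal congruence subgroup. Then $\GSO(\Lambda_p)$ acts on $\Lambda_p^2/L$ through $K_0$. Suppose that $x_0\in\Lambda_p^2$ and that $Q(x_0)$ is non-singular, and let $\sT_L\subset K_0$ be the stabiliser of $x_0L$. The orbit of $x_0L$ is open, so $C(K_0/\sT_L,E)$ is a direct summand of $C(\Lambda_p^2/L,E)$.

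For $v\in\pi_p$ and a closed subgroup $\sT_0\subset K_0$, the $\sT_0$-average of $v$ is fixed by an open subgroup containing $\sT_0$. By Shapiro's lemma it defines a class
\[[v]_{\sT_0}\in H^r(X_{K_0U^p},C(K_0/\sT_0,E))\]
with locally constant coefficients. At deep level, a class $\varphi$ with coefficients in locally constant functions on $\Lambda_p^2$ has the form $\sum\varphi_j\otimes f_j$. We then put $\Theta^{\cl}(\varphi,f^p)=\sum\Theta^{\cl}(\varphi_j,f^p\otimes f_j)$. Call a linear form $\ell:\pi_p\to\C$ \emph{bounded} if it is bounded on each $G_p$-orbit.

\begin{prop}\label{prop:nv}
Let $\psi$ be admissible. There are $f^p$ standard outside $\Sigma$, a non-singular $x_0\in\Lambda_p^2$, a maximal torus $\sT\subset G_p$, and a non-zero bounded linear form $\ell$ on $\pi_p$, with the following property. If $\ell(v)\ne0$, then for all small enough $L$ the group $\sT_L$ is open in $\sT$, and $\Theta^{\cl}(\psi[v]_{\sT_L},f^p)$ is non-zero on a component $\widetilde Y_\nu$ with $\nu_p=1$.
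\end{prop}
\begin{proof}
Take the lift of Lemma \ref{lem:takeda}. After translating the data at $p$, it has a non-zero Fourier coefficient at some $g$ with $g_p=1$. Its index is $\beta=Q(x_0)$ for some $x_0\in V^2$, and is positive definite. Dilating $f$ by a power of $p$, we may assume that $x_0\in\Lambda_p^2$.

Fix $g$ and $f^p$, and let $v$ and $f_p$ vary. By Witt's theorem the coefficient unfolds to
\[\int_{\SO(x_0^\perp)_p\backslash\SO(V_p)}\ell(hv)f_p(h^{-1}x_0)\,dh,\]
where $\ell$ is non-zero and invariant under $\SO(x_0^\perp)_p$. Here $\ell(v)$ is the integral of the automorphic form attached to $\psi v$ against a fixed finite measure. As $G$ is anisotropic, $\ell$ is bounded.

The elements of $H(F_0\otimes\Q_p)$ acting on the plane spanned by $x_0$ by proper similitudes form a maximal torus. Let $\sT$ be its image in $G_p$. For small $L$ the group $\sT_L$ is open in $\sT$, and as $L$ shrinks it decreases to the image of $\SO(x_0^\perp)_p\cap\SO(\Lambda_p)$. So for small $L$ the $\sT_L$-average of $v$ has the same image under $\ell$ as $v$.

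The compact sets $\{x\in\GSO(\Lambda_p)x_0L:Q(x)=\beta\}$ decrease to $\SO(\Lambda_p)x_0$. This orbit is open in $\{Q(x)=\beta\}$, so the sets are equal to it for small $L$. The $\beta$-th coefficient of $\Theta^{\cl}(\psi[v]_{\sT_L},f^p)$ is then a positive multiple of $\ell(v)$.
\end{proof}

\section{Theta lifting II: Abelian schemes and $p$-adic coefficients}\label{sec:padic}

\subsection{The theta class}\label{ss:class}
Let $(\cA,\lambda)$ be a member of the family above, or of its integral model at $p$, over an affine base $\Spec B$. For a small enough $\cO_{F_0}$-lattice $\Lambda\subset V$, put $\cA_\Lambda=\cA\otimes_{\cO_{F_0}}\Lambda$. Let $\cL$ be the pullback of the Poincar\'e bundle along
\[(1,\lambda\otimes\tfrac12(\ ,\ )):\cA_\Lambda\to\cA_\Lambda\times\cA_\Lambda^\vee.\]
It is equivariant for $\SO(\Lambda)$, and compatible with shrinking $\Lambda$.

On a complex fibre, the Hermitian form of $\cL$ is a sum, over the real places of $F_0$, of a positive definite form of rank $2$ tensored with the form on $V$. So $\cL$ is non-degenerate of index $2r$. By \cite[\S16]{Mum} its cohomology is concentrated in degree $2r$, and
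\[\cE_\Lambda=H^{2r}(\cA_\Lambda,\cL)\]
is locally free and commutes with base change. For $\Gamma\subset\SO(\Lambda)$ it follows that the equivariant cohomology group $H^{2r}_\Gamma(\cA_\Lambda,\cL)$ equals $\cE_\Lambda^\Gamma$. Restriction to the zero section therefore gives
\[\theta_0:\cE_\Lambda^\Gamma\to H^{2r}(\Gamma,B).\]

Now suppose that $B$ is $p$-adically complete, that $\lambda$ is prime to $p$, that $\Lambda\otimes\Z_p=\Lambda_p$, and that we are given an $\cO_p$-linear isomorphism of formal groups $\widehat\cA\cong\widehat{\mathbb G}_m\otimes\cO_p^2$. The character group of $\widehat\cA_\Lambda$ is then $\Lambda_p^2$, via the trace form, so its ring of functions is the ring of measures $\Meas(\Lambda_p^2,B)$.

Over $B/p^n$, a biextension by $\mathbb G_m$ of two multiplicative $p$-divisible groups has a unique trivialisation. Indeed it is classified by a map from a multiplicative to an \'etale $p$-divisible group, and it has no automorphisms. So $\cL$ has a canonical, hence $\Gamma$-invariant, trivialisation on $\widehat\cA_\Lambda$. Restriction to the formal group gives
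\[\theta:\cE_\Lambda^\Gamma\to H^{2r}(\Gamma,\Meas(\Lambda_p^2,B)).\]
Both $\theta_0$ and $\theta$ commute with base change and with shrinking $\Gamma$. They also commute with $\Gamma$-equivariant isogenies preserving $\cL$, which for $\theta$ should have degree prime to $p$.

\subsection{Comparison over $\C$}
Over $\widetilde Y$ put $\cE=\varinjlim_\Lambda\cE_\Lambda$, the limit being over all small lattices. Each $\cE_\Lambda$ has the dimension of the irreducible weight one representation of the theta group of $\cL$ \cite[\S\S16, 23]{Mum}. So each fibre of $\cE$ is the irreducible smooth representation of the Heisenberg group of the rational Tate module of $\cA\otimes V$ \cite{MNN}. On $\widetilde Y_{\nu(h)}$, the map $\eta\otimes\nu(h)^{-1}h$ identifies this group with the standard Heisenberg group, which acts on $\cS$.

\begin{prop}\label{prop:comp}
For $h\in H(\A^\infty)$ and $s\in\widetilde Y_{\nu(h)}$ there is a unique isomorphism of Heisenberg representations $i_{s,h}:\cS\to(\cE\otimes\uom^2)_s$ such that $\theta_0(i_{s,h}f)=\KM_f(s,h)$. Moreover:
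\begin{enumerate}
\item $s\mapsto i_{s,h}f$ is an algebraic section at some finite level;
\item $i_{sg,hh'}f=i_{s,h}(\omega(g,h')f)$ whenever $\nu(g)=\nu(h')$;
\item if $\gamma\in H(F_0)$ has multiplier $u$, then the quasi-isogeny $u^{-1}\gamma$ of $\cA\otimes V$ carries $i_{s,h}$ to $i_{us,\gamma h}$.
\end{enumerate}
\end{prop}
\begin{proof}
The set of $\tau$ at which all the $\KM_f(\tau,1,1)$ vanish is closed and stable under $\Sp_4(F_0)$. It is proper by Lemma \ref{lem:takeda}, so it is empty. With Schur's lemma this gives uniqueness. Uniqueness and the equivariance of the theta kernel give (2) and (3).

For existence we may take $s=(\tau,1)$ and $h=1$; the general case follows on composing with $\omega(g,h)$. Fourier expansion identifies the smooth sections of $\cL$ on the tower $(\cA_\Lambda)$ with $\cS(V_\R^2)\otimes\cS$ \cite{MNN}. Evaluation at the origin becomes summation over $V^2$. The Cauchy--Riemann operators become the constant vector fields on $V_\R^2$, conjugated by $e(\tr\tau Q(x))$. These identities do not involve the signature of $V$.

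The Dolbeault complex is therefore $\Omega^\bullet_\tau\otimes\cS$, where $\Omega_\tau^\bullet$ is the de Rham complex of forms $\xi$ on $V_\R^2$ such that $e(\tr\tau Q(x))\xi$ is Schwartz. For torsion-free $\Gamma$, equivariant cohomology is computed by $\Gamma$-invariant forms on $X_G$ with values in this complex.

The Gaussian in $e(\tr\tau Q(x))\xi_\tau$ is that of a positive definite majorant of $Q$. Hence $\xi_\tau\otimes f$ is an equivariant cocycle of degree $2r$, whenever $\Gamma$ fixes $f$. Restricting it to the origin discards the terms of positive Dolbeault degree and sums over $V^2$, which gives $\KM_f$. Let $i_{s,1}f$ be its class in $\cE_s$, represented by $\xi_\tau|_{\{z\}\times V_\R^2}\otimes f$ for any $z\in X_G$. This map commutes with the Heisenberg group. It is non-zero because some $\KM_f$ is, so it is an isomorphism.

For (1), the Heisenberg-equivariant maps $\cS\to\cE\otimes\uom^2$ form a holomorphic line bundle on $\mathfrak H$. If $i'$ is a local generator, then $i=(\KM_f/\theta_0(i'f))\,i'$ wherever $\KM_f\ne0$, so $i$ is holomorphic. By (2), $s\mapsto i_{s,h}f$ descends to a finite level. There the boundary of the minimal compactification has codimension at least $2$, so every holomorphic section of an algebraic vector bundle is algebraic.
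\end{proof}

\subsection{The $p$-adic lift}
At hyperspecial level at $p$, the varieties $\widetilde Y$ and $Y$ have smooth integral models \cite[\S3]{BCGP}. The first classifies $(\cA,\lambda,\eta^p)$ up to prime-to-$p$ isogeny. The second is its quotient by the group $\Delta$ of totally positive elements of $F_0$ which are units at $p$. Over the formal ordinary loci, let $\widetilde\Ig$ and $\Ig$ be the $\GL_2(\cO_p)$-torsors of isomorphisms $\widehat\cA\cong\widehat{\mathbb G}_m\otimes\cO_p^2$. By a \emph{$p$-adic form} we mean an element of $H^0(\Ig/L,\uom^2)[1/p]$, for some $L$ and some finite tame level.

Let $\varphi\in H^r(X_{K_0U'},C(\Lambda_p^2/L,E))$, for any tame level $U'$, and let $f^p$ be a Schwartz function away from $p$. Choose a neat compact open subgroup $U_1\subset\SO(V)(\A^{\infty,p})$ fixing $\varphi$ and $f^p$. For $h\in H(\A^{\infty,p})$ put
\[\Gamma_h=\SO(V)(F_0)\cap\SO(\Lambda_p)hU_1h^{-1},\]
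and let $\varphi_h\in H^r(\Gamma_h,C(\Lambda_p^2/L,E))$ be the pullback of $\varphi$ along $z\mapsto(z,h)$.

Consider the section $i_h=i_{-,h}(f^p\otimes1_{\Lambda_p^2})$. By Proposition \ref{prop:comp} it has level prime to $p$ and is fixed by $\Gamma_h$. It is also fixed by the $p$-adic Tate module of $\cA\otimes\Lambda_p$, so it lies in $\cE_\Lambda\otimes\uom^2$ for a $\Gamma_h$-stable $\Lambda$ with $\Lambda\otimes\Z_p=\Lambda_p$. Being algebraic, it is defined over a finite extension of $\Q_p$, and a $p$-power multiple of it is integral. So we can apply $\theta$ to it, locally on $\widetilde\Ig$.

On the part of $\widetilde\Ig$ where $\eta^p$ has multiplier $\nu$, put
\begin{equation}\label{eq:lift}
\widetilde\Theta(\varphi,f^p)=\operatorname{vol}(U_1)\sum_h\big\langle\varphi_h\cup\theta(i_h),[\Gamma_h\backslash X_G]\big\rangle.
\end{equation}
The cup product pairs functions with measures. The sum is over the finite, possibly empty, set
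\[(\SO(V)(F_0)\cap\SO(\Lambda_p))\backslash\{h\in H(\A^{\infty,p}):\nu(h)=\nu\}/U_1.\]
By Proposition \ref{prop:comp}(2) and (3) it does not depend on the representatives or on $U_1$.

If $u\in\Delta$ is a multiplier of $H(\A^{\infty,p})$, then it is a multiplier of $H(F_0)$, by the Hasse norm theorem. By weak approximation for $\SO(V)$ it is then the multiplier of a rational similitude preserving $\Lambda_p$. So it fixes \eqref{eq:lift}, by Proposition \ref{prop:comp}(3). Any other $u\in\Delta$ moves the set of adelic multipliers to a disjoint set. We let $\Theta(\varphi,f^p)$ be the sum of the translates of \eqref{eq:lift} over $\Delta$ modulo multipliers; these translates have disjoint supports.

\begin{prop}\label{prop:lift}
$\Theta(\varphi,f^p)$ is a $p$-adic form, fixed by the centre of $\GSp_4(\A^{\infty,p})$.
\begin{enumerate}
\item For $(g,h)$ away from $p$ with $\nu(g)=\nu(h)$, we have $g\Theta(\varphi,f^p)=\Theta(h\varphi,\omega(g,h)f^p)$.
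\item If $\varphi$ has locally constant coefficients, and $\Theta^{\cl}(\varphi,f^p)$ is non-zero on some $\widetilde Y_\nu$ with $\nu_p=1$, then $\Theta(\varphi,f^p)\neq0$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows from Proposition \ref{prop:comp}(2). It shows that $\Theta(\varphi,f^p)$ has finite tame level. It also shows that the centre acts trivially, since by \eqref{eq:weil} a pair of equal scalars acts trivially on $\cS$. Changing the trivialisation of $\widehat\cA$ by an element of $L$ translates $\Lambda_p^2$ on the right by an element of $L$, which fixes the coefficients of $\varphi$. So $\Theta(\varphi,f^p)$ descends to $\Ig/L$.

For (2), take a $\overline\Q_p$-point with good ordinary reduction and an Igusa structure. Extend the latter to a symplectic basis of the $p$-adic Tate module, so that the Tate module of $\widehat\cA$ is the Lagrangian acting on $\cS$ by multiplication. This gives a point $s\in\widetilde Y$ with $\nu_p=1$.

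A character $f_p$ of $\Lambda_p^2$ of finite order is a torsion point of $\widehat\cA_\Lambda$, and integrating $f_p$ against a measure is evaluation at this point. By uniqueness, our trivialisation of $\cL$ at these points is the one given by the canonical splitting of the Heisenberg group over the isotropic subspace $V_p\widehat\cA\otimes V$. So evaluation at the point is the action of an element of the Heisenberg group, followed by restriction to the origin. That element takes $1_{\Lambda_p^2}$ to $f_p$. Thus
\[\theta(i_h)(f_p)=\theta_0(i_{s,h}(f^p\otimes f_p))=\KM_{f^p\otimes f_p}(s,h).\]
By linearity this holds for all locally constant $f_p$ on $\Lambda_p^2$. Since $\SO(V)(F_0)$ is dense in $\SO(V_p)$, the value of \eqref{eq:lift} at our point is $\Theta^{\cl}(\varphi,f^p)(s)$. At each finite level the points $s$ contain a non-empty $p$-adically open subset of the connected variety $\widetilde Y_\nu$, so they are Zariski dense in it.
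\end{proof}

\subsection{Hecke operators}
Let $\q\nmid p$ be good, with uniformiser $\varpi_\q$. Let $T_\q$ be the Hecke operator of $\diag(\varpi_\q,\varpi_\q,1,1)$. Let $Z_\q$ be the spherical operator of $\Sp_4$ whose Satake transform is the trace of the five-dimensional representation. On forms with trivial central character, the spin Hecke polynomial is
\[P_\q(X)=X^4-q^{-1}T_\q X^3+q(Z_\q+1)X^2-T_\q X+q^2.\]
We extend $\Theta$ linearly to coefficients in a finite-dimensional $E$-algebra $A$.

\begin{prop}\label{prop:hecke}
Suppose that $f^p$ is standard at $\q$, and that $\varphi$ is spherical at $\q$, with $T_w\varphi=t_w\varphi$ and $t_w\in A$ for $w|\q$. Then $\Theta(\varphi,f^p)$ is spherical at $\q$, and $P_\q(X)$ acts on it by
\[(X^2-t_wX+q)(X^2-t_{w^c}X+q)\quad\text{or}\quad X^4-t_wX^2+q^2,\]
according as $\q$ is split or inert in $F$.
\end{prop}
\begin{proof}
We use only Proposition \ref{prop:lift}(1) and identities in the local Weil representation. Sphericity is clear. Write $\Lambda=\Lambda_\q$ and $f=1_{\Lambda^2}$, and suppress the other factors of $f^p$.

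By the theorem of Howe and Rallis (\cite[Ch.~5]{MVW}, \cite{Ral}), we have $Z_\q f=\chi(\q)(1+Z')f$. Here $Z'$ is the spherical operator of the orthogonal group whose Satake transform is the trace of the four-dimensional representation. On $\varphi$ it acts by $t_wt_{w^c}/q$ in the split case and by $t_w/q$ in the inert case. This gives the coefficient of $X^2$.

For $T_\q$ we follow Yoshida \cite{Yos}. Let $g_j$ be the usual coset representatives in the Siegel parabolic, let $g_0=\diag(1,1,\varpi_\q,\varpi_\q)$, and put $f'=\sum_j\omega(g_0^{-1}g_j)f$. By \eqref{eq:weil}, $f'$ is supported on those $y\in\varpi_\q^{-1}\Lambda^2$ whose components span a totally isotropic subspace of $\varpi_\q^{-1}\Lambda/\Lambda$, for the form $\varpi_\q^2Q$. For such $y$,
\[qf'(y)=1+\chi(\q)n_1+qn_2,\]
where $n_i$ is the number of $i$-dimensional subspaces in the kernel of $y:(\cO_{F_0}/\q)^2\to\varpi_\q^{-1}\Lambda/\Lambda$.

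If $\q$ is inert there are no isotropic planes, and the values in ranks $1$ and $0$ are $1-1$ and $1-(q+1)+q$. So $f'=0$, and $T_\q$ kills the lift.

If $\q$ is split, the values in ranks $2,1,0$ are $1$, $2$ and $2q+2$. These count the isotropic planes $\Lambda'/\Lambda$ containing the image of $y$, so $qf'=\sum_{\Lambda'}1_{\Lambda'^2}$. Choose $h$ of multiplier $\varpi_\q$. Each $h\Lambda'$ is self-dual, so it equals $h_{\Lambda'}\Lambda$ for some $h_{\Lambda'}\in\SO(V_\q)$. Therefore
\[T_\q\Theta(\varphi,f)=\Theta(h\varphi,\omega(g_0,h)f')=q\sum_{\Lambda'}\Theta(h_{\Lambda'}^{-1}h\varphi,f).\]
There are two rulings, each consisting of $q+1$ planes. The element $h_{\Lambda'}^{-1}h$ lies in the double coset of $T_w$ for one ruling, and in that of $T_{w^c}$ for the other. The group $\SO(\Lambda)$ fixes $f$ and permutes the $q+1$ single cosets in each double coset transitively. So the sum is $\Theta((T_w+T_{w^c})\varphi,f)$, as required.
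\end{proof}

\section{Galois representations}\label{sec:gal}

\subsection{A criterion for existence}
\begin{thm}\label{thm:crit}
Let $A$ be a finite-dimensional local $E$-algebra with residue field $E$, and let $t_w\in A$ lift $a_w$ for $w\notin S$. Assume the following.
\begin{itemize}
\item[$(*)$] For every maximal torus $\sT\subset G_p$ and every non-zero bounded linear form $\ell$ on $\pi_p$, there is a vector $v$ with $\ell(v)\ne0$ such that, for every open subgroup $\sT_0\subset\sT\cap K_0$, the class $[v]_{\sT_0}$ lifts to a class $\Phi\in H^r(X_{K_0U^p},C(K_0/\sT_0,A))$ with $T_w\Phi=t_w\Phi$ for all $w\notin S$.
\end{itemize}
Then there is a continuous representation $\rho:G_{F,S}\to\GL_2(A)$ such that $\rho(\Frob_w)$ has characteristic polynomial $X^2-t_wX+q_w$ for every $w\notin S$.
\end{thm}
\begin{proof}
We may enlarge $E$ during the proof, since a deformation of an absolutely irreducible representation is defined over its ring of traces.

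Choose $D_0$, $\delta$ and an admissible $\psi$. Proposition \ref{prop:nv} gives $f^p$, $x_0$, $\sT$ and $\ell$. Take $v$ as in $(*)$, a small enough $L$, and the class $\Phi$ for $\sT_0=\sT_L$. By Propositions \ref{prop:nv} and \ref{prop:lift}(2), the $A$-valued $p$-adic form $\Theta(\psi\Phi,f^p)$ is non-zero modulo $\m_A$. Proposition \ref{prop:hecke} and Lemma \ref{lem:app} now give a continuous four-dimensional determinant of $G_{F_0,\Sigma}$ over $A$. Its Frobenius polynomials are those of Proposition \ref{prop:hecke}, with $\psi(w)t_w$ in place of $t_w$.

Its reduction is $\Ind(\rho_\pi\otimes\psi)$, which is irreducible because $\psi$ has a witness. So it comes from a representation $W$ over $A$ \cite[Thm.~2.22]{Che}. The trace of $W$ vanishes off $G_F$, so $W\cong W\otimes\chi$. Scale such an isomorphism to have square $1$. Its eigenspaces show that $W=\Ind(\rho_\psi\otimes\psi)$ for a deformation $\rho_\psi$ of $\rho_\pi$. The Frobenius polynomials show that $W^*\cong W\otimes\epsilon$. Comparing reductions, we get $\rho_\psi^*\cong\rho_\psi\otimes\epsilon$, and hence $\det\rho_\psi=\epsilon^{-1}$.

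Put $\kappa=\psi\psi^c$. For $w$ outside $\Sigma$, the representation $\rho_\psi$ is unramified at $w$. If $w$ is inert over $F_0$ then $\tr\rho_\psi(\Frob_w)=t_w$. If $w$ is split then
\begin{equation}\label{eq:split}
\tr\rho_\psi(\Frob_w)+\kappa(w)\tr\rho_\psi(\Frob_{w^c})=t_w+\kappa(w)t_{w^c}.
\end{equation}

We claim that $\rho_\psi$ is independent of all choices. Let $\psi'$, $\kappa'$ come from a second set of choices. Comparing both with a third, we may assume that $\psi'$ has a witness at which $\kappa$ is unramified. There $\kappa\kappa'$ is ramified, while $\rho_\pi\oplus\kappa\rho_\pi^c$ is not. So $\rho_\pi$ and $\kappa\rho_\pi^c$ remain irreducible and non-isomorphic on $G'=\ker(\kappa\kappa')$. Split places have density one in $F$, so \eqref{eq:split} gives
\[\tr\rho_\psi+\kappa\tr\rho_\psi^c=\tr\rho_{\psi'}+\kappa\tr\rho_{\psi'}^c\quad\text{on }G'.\]
A residually multiplicity-free pseudocharacter has at most one decomposition lifting its residual one \cite[Prop.~1.5.1]{BC}. Hence $\rho_\psi$ and $\rho_{\psi'}$ are isomorphic on $G'$. By Schur's lemma they differ by a character of $G_F/G'$ which is trivial modulo $\m_A$, and so trivial. This proves the claim. Call the common representation $\rho$.

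Given $w\notin S$, we can make our choices so that $w$ lies outside $\Sigma$. So $\rho$ is unramified at $w$, and has the right trace if $w$ is inert. If $w$ is split, we can also give $\kappa(w)$ either sign. Adding the two resulting instances of \eqref{eq:split} gives $\tr\rho(\Frob_w)=t_w$.
\end{proof}

\section{Applications to completed homology and eigenvarieties}\label{sec:app}
We write $n=[F:\Q]$.

\subsection{The supersingular block}
In this subsection and the next, $p$ splits completely in $F$ and $\pi$ is supersingular. Write $G_w=\PGL_2(F_w)$ and $K_w=\PGL_2(\cO_{F_w})$. The representation $\bar\pi_w=\cInd_{K_w}^{G_w}k/(T_w)$ is irreducible and admissible \cite{Bre}. Put $\bar\pi=\bigotimes_{w|p}\bar\pi_w$.

Let $P_w$ be a projective envelope of $\bar\pi_w^\vee$ in the dual of the category of locally admissible $\cO[G_w]$-modules. We use the following results of \cite[Cor.~5.18, \S6]{Pas}.
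\begin{itemize}
\item The block of $\bar\pi_w$ contains no other irreducible object.
\item $\End(P_w)$ is a power series ring in three variables over $\cO$, and $P_w$ is flat over it, with fibre $\bar\pi_w^\vee$.
\item Injective locally admissible representations of $G_w$ are injective as smooth representations of $G_w$, and hence of $K_w$.
\end{itemize}
By \cite[Lem.~B.7, B.8]{GN}, locally admissible representations of $G_p$ are locally finite. After a finite extension of scalars, the projective envelopes in the dual category are completed tensor products of those for the $G_w$. In particular $P=\widehat\bigotimes P_w$ is a projective envelope of $\bar\pi^\vee$. Its endomorphism ring $R$ is a power series ring in $3n$ variables, and $\Hom_{G_p}(P,-)$ identifies the block of $\bar\pi^\vee$ with the category of pseudocompact $R$-modules.

Put $N_i=\Hom_{G_p}(P,\widetilde H_i(X_{U^p},\cO))$. By admissibility this is a finite $R$-module. As in the introduction, $\TT$ is the $R$-algebra generated by the $T_w$ in $\End_R(N_r)$. For a $G_p$-module $M$ we have the $p$-arithmetic cohomology groups
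\[H^*(M)=H^*\big(G(F_0),C(G(\A^{\infty,p})/U^p,M)\big),\]
as in \cite{Tar}. They have Hecke-equivariant restriction maps to $H^*(X_{K_0U^p},M)$.

\begin{lem}\label{lem:ss}
If $N'$ is an $R$-module which is finite over $\cO$, there is a Hecke-equivariant spectral sequence $\Ext^j_R(N_i,N')\Rightarrow H^{i+j}(P\otimes_RN')$.
\end{lem}
\begin{proof}
Taking a limit of finite groups, we may assume that $N'$ has finite length. Put $M=P\otimes_RN'$. The smooth coinduction of $E/\cO$ from the trivial group to $G_p$ is injective and represents Pontryagin duality. Its $p$-arithmetic cohomology, formed in smooth representations, is completed cohomology. This gives a spectral sequence
\[\Ext^j_{G_p}(M^\vee,\widetilde H_i^\vee)\Rightarrow H^{i+j}(M),\]
with $\Ext$ computed in smooth representations. The same groups computed in locally admissible representations are $\Ext_R^j(N_i,N')$.

To compare the two, it is enough to show that the smooth groups $\Ext^j_{G_p}(\bar\pi,J)$ vanish for $j>0$ when $J$ is an injective locally admissible representation. Resolve $\bar\pi$ by the Koszul complex of the $T_w$ on $\cInd_{K_0}^{G_p}k$. This shows that these groups commute with direct sums, so we may assume that $J$ is dual to a tensor product of projectives $J_w^\vee$. The groups are then computed by
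\[\bigotimes_{w|p}\Big[J_w[\varpi]^{K_w}\xrightarrow{T_w}J_w[\varpi]^{K_w}\Big].\]
Each factor computes $\Ext^*_{G_w}(\bar\pi_w,J_w)$, which is concentrated in degree $0$.
\end{proof}

The next lemma is what allows torus-invariant vectors to deform.

\begin{lem}\label{lem:tree}
Let $\sT=\prod\sT_w$ be a maximal torus of $G_p$, and let $\sT'=\prod\sT'_w$, where $\sT_w'\cong\Z_p$ is open in $\sT_w$. Then $\bar\pi^\vee$ is a projective pseudocompact $k[[\sT']]$-module.
\end{lem}
\begin{proof}
It suffices to treat one factor. Since $k[[\sT'_w]]$ is a discrete valuation ring, we need only show that $\bar\pi_w^\vee$ has no non-zero $\sT'_w$-invariant element. Such an element is an invariant $k$-valued function $\phi$ on the vertices of the tree, whose sum over the neighbours of each vertex is zero.

The torus $\sT_w$ preserves an apartment, a vertex or an edge, which we call the core. The stabiliser in $\sT_w$ of a vertex $b$ off the core permutes transitively the $p$ neighbours of $b$ further from the core. It lies in $\sT'_w$ once $b$ is far enough out. For such $b$ these $p$ neighbours contribute zero to the sum, so $\phi$ vanishes at the remaining neighbour. Thus $\phi$ is supported within a bounded distance of the core.

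If $\phi\ne0$, take a vertex $a$ of its support at maximal distance from the core, and a neighbour $b$ of $a$ further out. The sum over the neighbours of $b$ is $\phi(a)\ne0$, a contradiction.
\end{proof}

\subsection{The big Hecke algebra}
Let $M_0$ be the module of functions $G_p/K_0\to\cO$ on which $T_w=a_w$ for all $w|p$. It is the $\cO$-dual of $\cInd_{K_0}^{G_p}\cO/(T_w-a_w)$, a lattice in $\pi_p$. As $\cInd_{K_0}^{G_p}\cO$ is free over $\cO[T_w]_{w|p}$, we have $M_0/\varpi=\bar\pi^\vee$. Hence $M_0=P\otimes_{R,y}\cO$ for a homomorphism $y:R\to\cO$. Let $\widehat R$ be the completion of $R[1/p]$ at $y$. Let $\widehat N_i$ be the completion of $N_i[1/p]$ at the ideal generated by $\ker y$ and the $T_w-a_w$ for $w\notin S$.

\begin{prop}\label{prop:cyclic}
We have $\widehat N_i=0$ for $i<r$. Moreover $\widehat N_r\cong\widehat R/I$, where $I$ is a proper ideal generated by at most $n+r$ elements.
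\end{prop}
\begin{proof}
The groups $H^*(M_0)$ are computed by the Koszul complex of the $n$ operators $T_w-a_w$, $w|p$, on the cochains of $X_{K_0U^p}$. By \eqref{eq:mats}, $H^i(M_0)_\pi$ therefore vanishes for $i<r$, has dimension $1$ for $i=r$, and has dimension at most $n+r$ for $i=r+1$.

By Lemma \ref{lem:ss}, $\Ext^j_{\widehat R}(\widehat N_i,E)$ converges to $H^{i+j}(M_0)_\pi$. For the least $i$ with $\widehat N_i\ne0$, it follows that $H^i(M_0)_\pi=\Hom(\widehat N_i,E)$ is the first non-zero group. Hence $i=r$, and $\widehat N_r$ is cyclic. Finally $\Ext^1(\widehat N_r,E)$ embeds in $H^{r+1}(M_0)_\pi$, and its dimension is the minimal number of generators of $I$.
\end{proof}

\begin{thm}\label{thm:big}
Theorem \ref{i:big} holds.
\end{thm}
\begin{proof}
By Proposition \ref{prop:cyclic}, $y$ and the $a_w$ define a point $x$ of $\Spec\TT[1/p]$, with completed local ring $\widehat\TT_x=\widehat R/I$. By Krull's theorem its components have dimension at least $3n-(n+r)$. This proves (1).

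Let $A=\widehat\TT_x/\m^j$, let $t_w\in A$ be the image of $T_w$, and let $A^\circ\subset A$ be the image of $R$. Put $M=P\otimes_RA^\circ$. By Lemma \ref{lem:ss} and Proposition \ref{prop:cyclic},
\[H^r(M)_\pi=\Hom_{\widehat R}(\widehat N_r,A)\cong A.\]
A generator $\Psi$ satisfies $T_w\Psi=t_w\Psi$, and reduces to a generator $\Psi_0$ of $H^r(M_0)_\pi$. Each vector of $\pi_p$ is a continuous linear form on $M_0$. Applying it to $\Psi_0$ defines a $G_p$-equivariant map from $\pi_p$ to cohomology. This map is non-zero on the spherical vector, so after scaling it is the identification \eqref{eq:mats}.

We check $(*)$, for any $v$ with $\ell(v)\neq0$. Given $\sT_0$, choose $\sT'\subset\sT_0$ as in Lemma \ref{lem:tree}. The module $M$ is flat over $A^\circ$, with fibre $\bar\pi^\vee$, so it is projective over $A^\circ[[\sT']]$. Its $\sT'$-coinvariants are then projective over $A^\circ$. Consequently the $\sT_0$-average of $v$, seen as a linear form on $M_0$, lifts to a continuous $\sT'$-invariant $A^\circ$-linear map $\tilde v:M\to A$. Averaging over $\sT_0/\sT'$, we make $\tilde v$ invariant under $\sT_0$. The map
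\[M\to C(K_0/\sT_0,A),\qquad m\mapsto(g\mapsto\tilde v(g^{-1}m))\]
is $K_0$-equivariant, and carries $\Psi$ to an eigenclass $\Phi$ lifting $[v]_{\sT_0}$.

Theorem \ref{thm:crit} now gives a representation over each $\widehat\TT_x/\m^j$. By the Chebotarev density theorem its determinant takes values in the image of $\TT$, which is compact, and these determinants are compatible as $j$ varies. The kernels of the maps $\TT(x)\to\widehat\TT_x/\m^j$ have zero intersection. So the compact ring $\TT(x)$ is the inverse limit of these images, and (2) follows.
\end{proof}

\subsection{Eigenvarieties}
We now assume only that $p\ge5$ is unramified in $F$ and prime to $\mathfrak n$, and we fix $(\alpha_w)$ as in Theorem \ref{i:eig}. Realise $\pi_p$ as a principal series, that is, as the locally constant sections of a line bundle on $\prod_{w|p}\mathbb P^1(F_w)$. Let $\mathrm{Iw}\subset K_0$ be the Iwahori subgroup preserving the disc $\mathbb D=\prod\cO_{F_w}$. We choose the realisation so that the $\mathrm{Iw}$-fixed vector $v_{\mathbb D}$ supported on $\mathbb D$ has $U_w$-eigenvalues $\alpha_w$.

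Given a weight $\mu:\prod\cO_{F_w}^\times\to1+\m_A$, extend it trivially on $p$ and use it to twist the line bundle. Let $\mathcal D_\mu$ be the $A$-dual of the space of locally analytic sections supported on $\mathbb D$. Let $\cO_{\mathcal W}$ be the completed local ring of weight space at the trivial weight.

We recall two facts from the theory of overconvergent cohomology \cite[\S3]{Han}. First, there is a perfect complex $C^\bullet$ over $\cO_{\mathcal W}$, with a Hecke action, such that $C^\bullet\otimes_\mu A$ computes the generalised eigenspace at $x$ in $H^*(X_{\mathrm{Iw}U^p},\mathcal D_\mu)$. Second, as $v_p(\alpha_w)<1$, at the trivial weight pairing with $v_{\mathbb D}$ identifies this eigenspace with the classical one.

Since the $\alpha_w$ are simple roots, the classical eigenspace has dimension $\binom r{i-r}$ in degree $i$. So the minimal model of $C^\bullet$ begins in degree $r$ with $\cO_{\mathcal W}\to\cO_{\mathcal W}^r$. The homology in degree $r$ of the dual complex is thus a quotient of $\cO_{\mathcal W}$ by $r$ elements. This quotient is the Hecke algebra $\cO_x$ acting on it. Its components have dimension at least $n-l_0$.

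\begin{thm}\label{thm:eig}
Theorem \ref{i:eig} holds.
\end{thm}
\begin{proof}
Let $A=\cO_x/\m^j$, with weight $\mu$ and eigenvalues $t_w$. Then $H^r(C^\bullet\otimes A)\cong A$. So there is an eigenclass $\Psi\in H^r(X_{\mathrm{Iw}U^p},\mathcal D_\mu)$ whose reduction, paired with $v_{\mathbb D}$, is the classical class $v_{\mathbb D}$. We check $(*)$.

Let $\sT$ and $\ell$ be given. Let $\Omega$ be the product of the complements, in the $\mathbb P^1(F_w)$, of the fixed points of the $\sT_w$. The group $\sT$ acts freely on $\Omega$, with open orbits. We claim that $\ell$ is non-zero on the sections compactly supported in $\Omega$.

For each split $\sT_w$ choose $b_w\in\sT_w$ generating a non-compact subgroup. It acts on the fibres at the two fixed points by scalars $c_w$ and $c_w'$. These have complex absolute value different from $1$, because $\pi_w$ is generic and unitary. The operator $\prod(b_w-c_w)(b_w-c'_w)$ maps $\pi_p$ into the sections compactly supported in $\Omega$. Each of its factors acts injectively on bounded linear forms. This proves the claim.

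These sections are spanned by the $gv_{\mathbb D}$ with $g\in G_p$ and $g\mathbb D\subset\Omega$. Choose such a $v=gv_{\mathbb D}$ with $\ell(v)\ne0$. Given $\sT_0$, put $U'=K_0\cap g\mathrm{Iw}g^{-1}$ and $\sT'=\sT_0\cap U'$. The disc $g\mathbb D$ is a finite union of free open $\sT'$-orbits. Lifting the value of $v$ at one point of each orbit, we obtain a $\sT'$-invariant locally analytic section $\tilde v$ of the twisted bundle, supported on $g\mathbb D$ and lifting $v$.

As in the proof of Theorem \ref{thm:big}, $\tilde v$ defines a $U'$-equivariant map
\[g\mathcal D_\mu\to C(U'/\sT',A)\subset C(K_0/\sT_0,A).\]
Apply this map to the restriction of $g\Psi$ to level $U'$, and corestrict to $K_0$. The result is an eigenclass with eigenvalues $t_w$. Its reduction is $[\sT_0:\sT']\,[v]_{\sT_0}$, so $(*)$ holds.

Theorem \ref{thm:crit} gives a deformation of $\rho_\pi$ to each $\cO_x/\m^j$. These are determined by their traces, so they are compatible, and we pass to the limit.
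\end{proof}

\appendix
\section{Determinants attached to $p$-adic forms}\label{app}
We record a version of the usual argument with Hasse invariants; compare \cite{Sch}.

\begin{alem}\label{lem:app}
Let $A$ be a finite-dimensional local $E$-algebra, and let $\cF$ be an $A$-valued $p$-adic form which is non-zero modulo $\m_A$ and fixed by the centre. Suppose that for $\q\notin\Sigma$ it is spherical, and is an eigenvector for $T_\q$ and $Z_\q$ with eigenvalues in $A$. Then there is a continuous four-dimensional determinant of $G_{F_0,\Sigma}$ over $A$ whose characteristic polynomial at $\Frob_\q$ is the value of $P_\q(X)$ on $\cF$.
\end{alem}
\begin{proof}
Choose a neat level, hyperspecial outside $\Sigma$, at which $\cF$ is defined. Choose it at $p$ so that the generic fibre of $\Ig/L$ is open and closed in the locus of good ordinary reduction, and extend $\cF$ by zero to that locus. We give sections over this locus the supremum norm. Put $\mathcal H=\cO[T_\q,Z_\q]_{\q\notin\Sigma}$. It preserves the unit ball.

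A power of the Hasse invariant lifts to a classical form $\mathrm{Ha}$ of level prime to $p$. Taking a product of translates, we may assume that it is fixed by the centre. In the minimal compactification, the locus $\mathcal U$ where $|\mathrm{Ha}|=1$ is affinoid. It is the generic fibre of the formal completion of the normal affine scheme where $\mathrm{Ha}$ is invertible. So classical forms divided by powers of $\mathrm{Ha}$ are dense in $H^0(\mathcal U,\uom^2)$. The boundary has codimension at least $2$ in the special fibre, so the bounded section $\cF$ extends to $\mathcal U$ by the rigid analytic Hartogs theorem \cite{Lut}.

Let $M$ be the unit ball in the span of the coordinates of $\cF$. It is finite free over $\cO$ and stable under $\mathcal H$. Fix $j\ge1$. If $m$ is sufficiently divisible, then $\mathrm{Ha}^m$ is invariant modulo $p^j$ under the Hecke correspondences, since the normalising characters are then congruent to $1$. If $m$ is also large, each element of $\mathrm{Ha}^mM$ is congruent modulo $p^j$ to a classical form. We can take that form to have trivial central character, by approximating more closely and averaging. So the action of $\mathcal H$ on $M/p^j$ factors through its image $\mathcal H'$ in the endomorphisms of a space of classical forms of large parallel weight and trivial central character.

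In large weight this space is spanned by cuspidal eigenforms and by Klingen and Siegel Eisenstein series which are eigenforms \cite{Har}. So $\mathcal H'$ is reduced and $\cO$-flat. Each of these eigenforms has a Galois representation with Frobenius polynomials $P_\q$. For cusp forms this is \cite[Thm.~2.7.1]{BCGP}, up to a Tate twist. For Eisenstein series it follows from class field theory and the case of Hilbert modular forms. By \cite[Ex.~2.32]{Che} these representations glue to a determinant over $\mathcal H'$.

We obtain a determinant over the image of $\mathcal H$ in $\End(M/p^j)$. By the Chebotarev density theorem these are compatible as $j$ varies, and they give a continuous determinant over the image of $\mathcal H$ in $\End(M)$. Since $\cF$ is non-zero modulo $\m_A$, its annihilator in $A$ is zero. So the eigenvalue homomorphism $\mathcal H\to A$ factors through this image.
\end{proof}

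\end{document}
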